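# Universality for conditional measures at the hard edge: all configurations and all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We freeze the points of a configuration on the positive half-line that lie beyond $R$, and resample the remaining $N$ points as a log-gas at inverse temperature $\beta>0$. After an explicit dilation, the result is within $O(N^{-1})$ of the $\beta$-Bessel process in local total variation, uniformly over all configurations. A small correction of the dilation gives $O(N^{-2})$. In general neither rate can be improved. Without dilation, convergence holds if and only if the growth condition of Molag and Stevens is satisfied. We also determine all the associated Gibbs measures. The proof realises the gas as the image of a Jacobi ensemble under an independent random conformal map.

*Keywords:* Bessel point process, conditional measures, $\beta$-ensembles, rigidity, Gibbs measures, Loewner evolution.

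## 1. Main result

By a configuration we mean a sequence $X$ of points $0<p_1<p_2<\cdots$ with $\sum 1/p_k<\infty$. Molag and Stevens [MS] studied the orthogonal polynomial ensemble on $[0,R]$ with $N(R)=\#(X\cap(0,R])$ points and weight $t^\nu\prod_{p_k>R}(1-t/p_k)^2$. Under the **growth condition**
$$\lim_{k\to\infty}p_k/k^2=\pi^2, \tag{1.1}$$
they proved that its kernel converges, as $R\to\infty$, to the **Bessel kernel**
$$J_\nu(x,y)=\frac{J_\nu(\sqrt x)\sqrt y\,J_\nu'(\sqrt y)-J_\nu(\sqrt y)\sqrt x\,J_\nu'(\sqrt x)}{2(x-y)}.$$
We remove the growth condition, allow every inverse temperature, and find the rate of convergence.

Fix $\beta>0$ and $\nu>-1$, and put $\alpha=\beta(\nu+1)/2$. Let $N\ge1$, $R>0$, and let $\sigma$ be a non-negative measure on $[R,\infty)$ with $\int d\sigma(p)/p<\infty$. We write $P_{N,R,\sigma}$ for the law on $0<t_1<\dots<t_N<R$ with density proportional to
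$$\prod_{i<j}(t_j-t_i)^\beta\prod_i t_i^{\alpha-1}e^{-\beta V(t_i)},\qquad V(t)=-\int\log(1-t/p)\,d\sigma(p). \tag{1.2}$$
Its **scale** is
$$\tau=\min_{0<b\le R}T(b),\qquad T(b)=\frac1{\sqrt b}\Big(N+\int\big(1-\sqrt{1-b/p}\,\big)\,d\sigma(p)\Big). \tag{1.3}$$
The **conditional measure** $P_{X,R}$ is the case $N=N(R)$, $\sigma=\sum_{p_k>R}\delta_{p_k}$. We denote its scale by $\tau_R$. For $\beta=2$ it is the ensemble of [MS].

The **$\beta$-Bessel process** $\mathcal B$ is defined through the Laguerre ensemble, which is (1.2) on $(0,\infty)$ with $V(t)=t/2$. Ramírez and Rider [RR] proved that, for this ensemble, $(4Nt_1,4Nt_2,\dots)$ converges in finite-dimensional distributions to an increasing positive sequence tending to infinity. This limit is $\mathcal B$. For $\beta=2$ it is determinantal with kernel $J_\nu$ [F].

Let $d_L$ denote the total variation distance between the laws of two point processes restricted to $(0,L]$.

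**Theorem 1.1 (Main Theorem).** *Let $t$ have law $P_{N,R,\sigma}$. There is a number $\hat\tau>0$ with $|\hat\tau/\tau-1|\le C/N$ such that, for every $L>0$,*
$$d_L(4\tau^2t,\mathcal B)\le\frac{C_L}{N},\qquad d_L(4\hat\tau^2t,\mathcal B)\le\frac{C_L}{N^2}.$$
*Here $C$ depends only on $\beta,\nu$, and $C_L$ only on $\beta,\nu,L$.*

Thus every configuration, for instance $p_k=2^k$ or $p_k=k\log^2(k+1)$, produces the Bessel process on its own scale. For $\beta=2$, let $K_N$ be the normalized Christoffel–Darboux kernel of the weight $t^\nu e^{-2V(t)}$ on $[0,R]$.

**Corollary 1.2.** *Let $\beta=2$. As $N\to\infty$, uniformly in $R$, $\sigma$ and $x,y\in(0,L]$,*
$$\frac1{4\tau^2}K_N\Big(\frac x{4\tau^2},\frac y{4\tau^2}\Big)=J_\nu(x,y)+O\big((xy)^{\nu/2}/N\big).$$

**Corollary 1.3.** *For every configuration $X$, the following are equivalent:*

1. *$X$ satisfies (1.1).*
2. *$P_{X,R}\to\mathcal B$ in distribution, for the vague topology on $(0,\infty)$.*
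3. *$d_L(P_{X,R},\mathcal B)\to0$ for every $L$.*

*For $\beta=2$ they are also equivalent to $K_{N(R)}\to J_\nu$, uniformly on compact subsets of $(0,\infty)^2$.*

**Remark 1.4.** The exponents cannot be improved in general. Take $R=1$ and $\sigma=0$, so that $\tau=N$.

If $\alpha=1$, then $\mathbb P(t_1>s)=(1-s)^M$ with $M=N+\beta N(N-1)/2$. So the first point of $\mathcal B$ is exponential with rate $\beta/8$. Since $M/(4N^2)-\beta/8=(2-\beta)/(8N)$, the first bound of Theorem 1.1 is attained for $\beta\ne2$. For any $\hat\tau\sim N$, the function $u(x)=(1-x/(4\hat\tau^2))^M$ satisfies $|u(L)-u(L/2)^2|\asymp N^{-2}$. So the second bound is attained for every $\beta$.

For $\beta=2$ and general $\nu$, the value of $(xy)^{-\nu/2}K_N(x,y)$ at the origin is $(\nu+1)\binom{N+\nu}{N-1}^2$. This has relative correction $\nu(\nu+1)/N$, so Corollary 1.2 is sharp for $\nu\neq0$.

The paper is organised as follows.

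- Section 2 discusses earlier work and states the consequences for Gibbs measures.
- Section 3 relates the scale to the growth condition.
- Section 4 proves Theorem 1.1, assuming a conformal representation of the gas.
- Section 5 proves the corollaries.
- Section 6 constructs the representation.

## 2. Motivation

Bufetov proved that the determinantal Bessel process is rigid [B1] and that its conditional measures are the $P_{X,R}$ [B2]. Their limit was found in [MS], following the work of Kuijlaars and Miña-Díaz [KM] on the sine process. Theorem 1.1 extends all three results to every $\beta$, and gives a converse.

For a random configuration, let $\mathcal F_R$ be generated by $X\cap(R,\infty)$ and $N(R)$. We call $X$ **Gibbs** if, for every $R$, the conditional law of $X\cap(0,R]$ given $\mathcal F_R$ is $P_{X,R}$.

**Corollary 2.1.**

(a) *The process $X=\mathcal B$ is Gibbs and almost surely satisfies (1.1). Moreover $\mathbb E\,d_L(P_{X,R},\mathcal B)\le C_LR^{-1/2}$.*

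(b) *For $X=\mathcal B$, the $\sigma$-field $\mathcal F_\infty=\bigcap_R\mathcal F_R$ is trivial, and $N(R)$ is almost surely a function of $X\cap(R,\infty)$.*

(c) *A random configuration is Gibbs if and only if it has the law of $c\mathcal B$ for some random $c>0$ independent of $\mathcal B$.*

The link between Theorem 1.1 and the growth condition is the following deterministic fact.

**Proposition 2.2.** *A configuration satisfies (1.1) if and only if $\tau_R\to1/2$.*

In the bulk, the Gibbs property of $\mathrm{Sine}_\beta$ was proved in [DHLM]. Assiotis [A] proved uniqueness among stationary Gibbs measures of finite energy, and Assiotis and Suzuki [AS] proved tail triviality. Related characterisations appear in [CL, BH]. Corollary 2.1 is a hard-edge counterpart, with no invariance or energy assumption.

Rider and Waters [RW] proved hard-edge universality for $\beta\ge1$ and a fixed polynomial potential $V$ with $V(x^2)$ uniformly convex. Kwak [K] gives quantitative operator couplings for such potentials. The rate $N^{-2}$ after tuning the scale was found for certain statistics of the Laguerre ensemble by Forrester and Trinh [FT]. These results do not cover (1.2), where the potential varies with $N$ and may be singular at the right edge of the gas.

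Comparing $\beta$-ensembles by a change of variables goes back to [S, BFG]. Our change of variables is random and exact. Its ingredients come from the theory of Schramm–Loewner evolution (SLE): the martingale of Schramm and Wilson [SW], integration over screening charges as in Dubédat [D], and the martingale that couples SLE to the free field [MiS]. Liu [L] found a different connection, in which Jacobi ensembles appear as hitting points of SLE curves.

## 3. Proof of Proposition 2.2

We begin with some properties of (1.3). We have
$$T'(b)=-\tfrac12b^{-3/2}H(b),\qquad H(b)=N-\int\big((1-b/p)^{-1/2}-1\big)\,d\sigma(p).$$
The function $H$ is concave and non-increasing, and $H(0)=N$. Hence $T$ has a unique minimiser $b_*$. Also $H>0$ on $[0,b_*)$, and $H(b_*)=0$ if $b_*<R$. From $u/2\le1-\sqrt{1-u}\le(1-u)^{-1/2}-1$ we get
$$N\le\tau\sqrt{b_*}\le2N,\qquad\int\frac{d\sigma(p)}p\le\frac{2N}{b_*}. \tag{3.1}$$
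By concavity, $H(b)-N(1-b/b_*)$ is non-negative for $b<b_*$ and non-positive for $b>b_*$. Integration gives
$$T(b)-\tau\ge Nb^{-1/2}\big(1-\sqrt{b/b_*}\,\big)^2,\qquad0<b\le R. \tag{3.2}$$

For a measure $m$ on $(0,\infty)$, define
$$S_m(b)=\int\Big(b^{-1/2}-\sqrt{(1/b-1/x)_+}\Big)dm(x)=\frac12\int_0^{1/b}\frac{m((0,1/v])}{\sqrt{1/b-v}}\,dv. \tag{3.3}$$
If $m=\sigma+\sum_{i\le N}\delta_{t_i}$ with arbitrary $t_i\in(0,R]$, then
$$T(b)=S_m(b)+\sum_{i\le N}\sqrt{(1/b-1/t_i)_+}. \tag{3.4}$$

*Proof of Proposition 2.2.* Identify $X$ with its counting measure. By (3.4),
$$S_X(b_*)\le\tau_R\le S_X(R). \tag{3.5}$$
For fixed $b$ we have $H(b)\to\infty$ as $R\to\infty$, so $b_*\to\infty$. Condition (1.1) says that $N(x)\sim\sqrt x/\pi$. By (3.3) it implies $S_X(b)\to1/2$, and hence $\tau_R\to1/2$.

Conversely, suppose that $\tau_R\to1/2$. By (3.1), $N(R)\le C\sqrt R$. Let $m$ be a vague limit of $m_j=R_j^{-1/2}\sum_k\delta_{p_k/R_j}$, where $R_j\to\infty$. Then $S_X(R_jb)=S_{m_j}(b)\to S_m(b)$ locally uniformly, so $S_m\ge1/2$. In particular $m$ charges every interval $(0,r)$, since otherwise $S_m(0+)=0$.

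Fix $r>0$. By (3.1), the minimisers for $R=rR_j$, divided by $R_j$, have a limit point $b\in(0,r]$. Passing to the limit in (3.4) gives
$$S_m(b)=1/2,\qquad m((b,r))=0. \tag{3.6}$$

Suppose that $(b_0,b_1)$ is a component of the open set $\{S_m>1/2\}$. Applying (3.6) to each $r\in(b_0,b_1)$ shows that $b_0>0$ and $m((b_0,b_1))=0$. On this interval $b^{3/2}S_m'(b)$ is non-decreasing, by the same computation as for $T'$. It is positive somewhere, so $S_m$ increases from that point up to $b_1$. If $b_1<\infty$, this contradicts $S_m(b_1)=1/2$. If $b_1=\infty$, it contradicts $S_m(b)\le m((0,b_0])/\sqrt b$.

Thus $S_m\equiv1/2$. Abel inversion of (3.3) gives $m((0,x])=\sqrt x/\pi$. This holds for every limit $m$, which proves (1.1). ∎

## 4. Proof of Theorem 1.1

### 4.1 Notation and general remarks

Constants never depend on $N$, $R$ or $\sigma$. We may assume that $N$ is large, and we put $n=N-1$. An event is **very likely** if its complement has probability $O(n^{-3})$. The roots $\sqrt{z(z-b)}$ and $\sqrt{1/b-1/z}$ have the cut $[0,b]$ and are positive for $z>b$.

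Let $\mathbb H$ be the upper half-plane. Write $\eta=\operatorname{Im}w$ and $\varepsilon=1/100$. For $f$ holomorphic in $\mathbb H$, put
$$[f]=\sup_{w\in\mathbb H,\ |w|\le3}\eta^{1+\varepsilon}|f(w)|.$$
The sub-mean value inequality on discs of radius $\eta/2$ gives
$$[f]^q\le C_q\int_{w\in\mathbb H,\ |w|<5}\eta^{q+c}|f|^q\,dA\qquad\text{if }c\ge0\text{ and }q\ge100(c+2). \tag{4.1}$$

Let $\mathcal P$ be the set of univalent maps $\psi$ on $\mathbb C\setminus[1,\infty)$ that fix $0$ and send the upper and lower half-planes into themselves. Their Nevanlinna representation is
$$\psi(w)=\psi'(0)\int_0^1\frac{w\,d\rho(s)}{1-sw}, \tag{4.2}$$
where $\rho$ is a probability measure. So $\psi$ is increasing and convex on $(-\infty,1)$, and
$$y\le\psi(y)/\psi'(0)\le y/(1-y),\qquad0\le y<1. \tag{4.3}$$
The maps in $\mathcal P$ with $\psi'(0)=1$ form a compact family.

### 4.2 The reference ensemble

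By the **Jacobi ensemble** we mean $y=(y_1,\dots,y_n)$ with law $P_{n,1,\delta_1/2}$. Its weight is $y^{\alpha-1}(1-y)^{\beta/2}$. Put
$$G(w)=\sum_i\frac1{w-y_i},\qquad\Delta(w)=G(w)-\frac n{\sqrt{w(w-1)}}.$$
For smooth $\xi$ with $\xi(0)=0$, let $D_\xi=\sum_i\xi(y_i)\partial_i$. Integration by parts gives, for smooth $f$,
$$\mathbb E[D_\xi f+A_\xi f]=0, \tag{4.4}$$
where
$$A_\xi=\sum_i\Big(\xi'(y_i)+(\alpha-1)\frac{\xi(y_i)}{y_i}-\frac\beta2\frac{\xi(y_i)}{1-y_i}\Big)+\beta\sum_{i<j}\frac{\xi(y_i)-\xi(y_j)}{y_i-y_j}.$$
The proof of the next lemma uses the moment method of Bourgade, Mody and Pain [BMP].

**Lemma 4.1.** *For $w\in\mathbb H$ with $|w|\le5$ and $q\ge1$, we have $\|\Delta(w)\|_{L^q}\le C_q/\eta$.*

*Proof.* Put $s=\sqrt{w(w-1)}$, $U=sG$, $\Pi=U^2-n^2$, $\lambda=|s|/\eta$ and $Y=\lambda(n+|U|)$. Take
$$\xi(y)=\frac{y(1-y)}{w-y}=-\frac{s^2}{w-y}+y+w-1.$$
Then
$$A_\xi=-\tfrac\beta2\Pi+(1-\tfrac\beta2)\sum_i\xi'(y_i)+(\alpha-1)\big((1-w)G+n\big)-\tfrac\beta2(wG-n).$$
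We have $\eta\le2|s|^2$ and $\sum_i|w-y_i|^{-2}\le|G|/\eta$. Hence
$$|A_\xi+\tfrac\beta2\Pi|\le CY,\qquad|D_\xi\Pi|+|D_\xi\bar\Pi|\le CY^2.$$
Apply (4.4) to $f=\Pi^{k-1}\bar\Pi^k$ and use Young's inequality. This gives
$$\mathbb E|\Pi|^{2k}\le C_k\mathbb EY^{2k}\le C_k\lambda^{2k}\big(n^{2k}+\mathbb E|\Pi|^k\big),$$
so that $\|\Pi\|_{L^{2k}}\le C_k(n\lambda+\lambda^2)$.

Since $\arg w<\arg(w-y_i)<\arg(w-1)$, we have $\operatorname{Re}U>0$. Therefore $|U-n|\le\min(|\Pi|/n,|\Pi|^{1/2})$. Use the first bound if $\lambda\le n$ and the second otherwise. Both give $\|U-n\|_{L^{2k}}\le C_k\lambda$. ∎

We record three consequences.

- By (4.1), $[\Delta]$ has bounded moments of all orders. On the very likely event $[\Delta]\le n^\varepsilon$, the empirical measure of $y$ tends uniformly to the arcsine law. So $1/4<y_k<3/4$ is very likely when $|k-n/2|\le2$.
- Taking $\xi(y)=y$ and $f=1$ in (4.4) gives $\mathbb E(1-y_n)^{-1}\le Cn^2$. So $1-y_n\ge N^{-5}$ is very likely.
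- Let $\mathcal J_n$ be the process with points $x_i=4n^2y_i$. Since $\sum_i(\eta+y_i)^{-1}\le\sqrt2\,|G(i\eta)|$,
$$\Big\|\sum_i\frac M{M+x_i}\Big\|_{L^q}\le C_q\sqrt M,\qquad M\ge1. \tag{4.5}$$

### 4.3 The conformal representation

The following result is the main step. We prove it in Section 6. Here and in Section 4.4 the pair $(R,\sigma)$ may be random, in which case $P_{N,R,\sigma}$ is the conditional law of $t$ given this pair.

**Proposition 4.2.** *Let $t$ have law $P_{N,R,\sigma}$. It can be coupled with a Jacobi ensemble $y$ and a random $\psi\in\mathcal P$, independent of $y$, so that*
$$t_i=\psi(y_i),\qquad1\le i\le n.$$
*Moreover, put*
$$\mathcal G(z)=\sum_{i\le n}\frac1{z-t_i}+\int\frac{d\sigma(p)}{z-p},\qquad E=\{1/4<y_{\lceil n/2\rceil}<3/4\}.$$
*Then, for every $q\ge1$,*
$$\mathbb E\big(\mathbf 1_E\,[\psi'\cdot(\mathcal G\circ\psi)-G]^q\big)\le C_q. \tag{4.6}$$

The first points $y_i$ are of order $N^{-2}$. By (4.3), $\psi$ acts on them as the dilation by $\psi'(0)$, up to a relative error of order $N^{-2}$. So we need to determine $\psi'(0)$.

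### 4.4 Identification of the scale

**Proposition 4.3.** *There is a random variable $Q$, with bounded moments of all orders, such that very likely $|\tau\sqrt{\psi'(0)}-N|\le CQ$.*

*Proof.* Write $r=t_n$.

**Step 1: the field to the right of $r$.** Let $i\in\{n,N\}$ and $t_{N+1}=R$. Given the other points, $\log t_i$ has a log-concave density. Let $F$ be its distribution function. Then $\omega_i=-\log F(\log t_i)$ is a standard exponential variable.

If the logarithmic derivative of this density at $u'$ is $\lambda>0$, then $F(u)\le e^{-\lambda(u'-u)}$ for $u<u'$. Take $u=\log t_i$ and $u'=\log x$, and use $\log(x/t_i)\ge(x-t_i)/x$. This gives
$$\sum_{j\le N,\ j\ne i}\frac1{x-t_j}-V'(x)\le\frac{\omega_i}{\beta(x-t_i)},\qquad t_i<x<t_{i+1}.$$
We deduce that
$$\mathcal G(x)\le\frac{C(1+\omega_n+\omega_N)}{x-r},\qquad r<x<R. \tag{4.7}$$
Indeed, if $t_N\le(r+x)/2$, use $i=N$. Otherwise use $i=n$ at the point $r+(x-r)/4$, and note that $\mathcal G$ decreases on $(r,R)$.

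Now set
$$\mathcal E(w)=\psi'(w)\mathcal G(\psi(w))-\frac N{\sqrt{w(w-1)}},\qquad Q=1+\omega_n+\omega_N+[\Delta]+\mathbf 1_E[\mathcal E].$$
The moments of $Q$ are bounded, by Lemma 4.1 and (4.6). We work on the very likely event that $E$ holds, $Q\le N^\varepsilon$ and $1-y_n\ge N^{-5}$. The rest of the proof is deterministic, so we may dilate to make $\psi'(0)=1$.

**Step 2: a contour identity.** Let $1/8\le a\le y_n$ and $b=\psi(a)$. Let $\Gamma_a$ be the boundary of the rectangle $-1\le\operatorname{Re}w\le a$, $|\operatorname{Im}w|\le1$. On $\Gamma_a$ we have $\operatorname{Re}\psi\le b$ by (4.2), and $|\psi|\ge1/32$ by Koebe's theorem. Define
$$I(a)=\oint_{\Gamma_a}|\mathcal E|\,\min(1,|\psi-b|/b)^{1/4}\,|dw|.$$

We have $|\mathcal E|\le CQ$ on all sides of $\Gamma_a$ except the right one. Near $-1$ this follows from the maximum principle for $((w+1)^2-\frac14)^2\mathcal E(w)$ on $|w+1|\le\frac12$. On the right side, (4.2) gives $|\psi(a+i\eta)-b|\le\sqrt2\,(b-\psi(a-\eta))$. Hence
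$$I(a)\le CQ\Big(1+\int_0^{1/8}\min\Big(1,\frac{b-\psi(a-\eta)}b\Big)^{1/4}\frac{d\eta}{\eta^{1+\varepsilon}}\Big). \tag{4.8}$$
Also by (4.2),
$$b-\psi(a-\eta)\le\eta\psi'(a)\le\frac{\eta b}{a(1-a)}\le8N^5\eta b. \tag{4.9}$$
So $I(a)\le CN^\theta$, where $\theta=6\varepsilon$.

Let $S=S_m$ for $m=\sigma+\sum_{i\le n}\delta_{t_i}$. We claim that
$$S(b)-N=\frac1{2\pi i}\oint_{\Gamma_a}\mathcal E(w)\sqrt{1/b-1/\psi(w)}\,dw,\qquad\text{and hence}\quad|S(b)-N|\le CI(a). \tag{4.10}$$
For the first term of $\mathcal E$, substitute $z=\psi(w)$ and expand the contour to infinity. A unit mass of $m$ at $x$ then contributes the integrand of (3.3). For the second term, $\sqrt{1/b-1/\psi(w)}/\sqrt{w(w-1)}$ has no jump on $(0,a)$. Its only pole inside $\Gamma_a$ is at $0$, with residue $1$. This proves the claim. We also note that
$$T(b)=S(b)+b^{-1/2}+\sum_{i\le n}\sqrt{(1/b-1/t_i)_+}. \tag{4.11}$$

**Step 3: comparison with the minimiser.** Let $I_*=\sup_aI(a)$, so that $I_*\le CN^\theta$. We show that
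$$|\tau-N|\le C(1+I_*),\qquad\tfrac12\le b_*\le5,\qquad|r-b_*|\le CN^{-1/3}. \tag{4.12}$$
First, $\tau\le T(r)\le N+C(1+I_*)$. By (3.1), this gives $b_*\ge1/2>\psi(1/8)$.

If $b_*\le r$, then $\tau\ge S(b_*)\ge N-CI_*$. The rest of (4.12) follows from (3.1), and from (3.2) at $b=r$.

Suppose instead that $b_*>r$. For $r<x<R$, the same contour calculation gives
$$\frac1{2\pi i}\oint_{\Gamma_{y_n}}\mathcal E\,\frac{\sqrt{\psi(\psi-r)}}{x-\psi}\,dw=\sqrt{x(x-r)}\,\mathcal G(x)-h(x),$$
where
$$h(x)=n+\int\Big(1-\frac{\sqrt{p(p-r)}}{p-x}\Big)d\sigma(p).$$
This time the second term of $\mathcal E$ contributes nothing, as there is no pole at $0$.

Since $\operatorname{Re}\psi\le r$ on the contour, $|x-\psi|\ge\max(x-r,|\psi-r|)$. Therefore
$$\Big|\frac{\sqrt{\psi(\psi-r)}}{x-\psi}\Big|\le C\Big(\frac x{x-r}\Big)^{3/4}\min(1,|\psi-r|/r)^{1/4}.$$
With (4.7), this gives $h(x)\le CN^\theta(x/(x-r))^{3/4}$.

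For $r<u<R$, take $x=(r+u)/2$. Then $p-x\ge\sqrt{(p-r)(p-u)}$, so
$$H(u)\le1+h(x)\le CN^\theta(1-r/u)^{-3/4}.$$
Put $v=1-r/b_*$. Integrating $T'$ over $(r,b_*)$ and comparing with (3.2), we get
$$\tfrac14Nv^2\le\sqrt r\,(T(r)-\tau)\le CN^\theta v^{1/4}.$$
Hence $v\le CN^{-4(1-\theta)/7}$ and $T(r)-\tau\le CN^{\theta-(1-\theta)/7}\le C$. Together with (4.10), (4.11) and (3.1), this proves (4.12) in the second case too.

**Step 4: removing the factor $N^\theta$.** For $N^{-5}\le\eta\le1/8$,
$$\#\{i:y_i>y_n-\eta\}\le2\eta\,|G(y_n+i\eta)|\le C(N\sqrt\eta+N^\theta).$$
By monotonicity, the final bound holds for smaller $\eta$ as well. For $b=\psi(y_n-\eta)$, the estimates (3.2) and (4.10)–(4.12) now give
$$cN(b-b_*)^2\le T(b)-\tau\le C(N\sqrt\eta+N^\theta).$$
By (4.12) and convexity of $\psi$, it follows that for every $a\le y_n$,
$$\psi(a)-\psi(a-\eta)\le r-\psi(y_n-\eta)\le C(\eta^{1/4}+N^{-1/3}).$$
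Inserting this bound and (4.9) into (4.8) yields
$$I_*\le CQ\big(1+N^{-1/12+16\varepsilon/3}\big)\le CQ.$$
The proposition follows from (4.12). ∎

### 4.5 Comparison in total variation

The fluctuations of $\log\psi'(0)$ are of order at most $1/N$. After centring, they affect the law only at second order, because $\psi$ is independent of $y$.

**Lemma 4.4.** *We have $d_L(e^u\mathcal J_n,\mathcal J_n)\le C_L|u|$. Furthermore, let $\psi\in\mathcal P$ be independent of $y$, and suppose that for some number $c>0$,*
$$\mathbb E\min\big(1,|\log(\psi'(0)/c)|\big)^2\le Cn^{-2}.$$
*Then there is $\hat c=c(1+O(1/n))$ such that, for all $L$, every process $t$ whose first $n$ points are the $\psi(y_i)$ satisfies*
$$d_L(4n^2t/\hat c,\mathcal J_n)\le C_Ln^{-2}.$$

*Proof.* We use (4.4) in the variables $x_i=4n^2y_i$, for fields $\xi$ supported in a fixed bounded interval. Such a field satisfies
$$\Big|\frac{\xi(x)-\xi(x')}{x-x'}\Big|\le\frac{C\|\xi\|_{C^1}}{(1+x)(1+x')}.$$
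Put $Y=1+\sum_i(1+x_i)^{-1}$, which has bounded moments by (4.5). Then $|A_\xi|\le C\|\xi\|_{C^1}Y^2$, and likewise $|D_\xi A_\xi|\le C\|\xi\|_{C^2}^2Y^2$.

Let $\chi_u$ be a smooth family of diffeomorphisms fixing $0$ and equal to the identity outside that interval. For smooth $f$ and $\xi_u=\partial_u\chi_u/\chi_u'$,
$$\frac d{du}\mathbb Ef(\chi_u(x))=-\mathbb E\big[f(\chi_u(x))A_{\xi_u}\big]. \tag{4.13}$$
If $\chi_u$ is the flow of $\xi$, then $\xi_u=\xi$, and the second derivative is $\mathbb E[f(\chi_u(x))(A_\xi^2+D_\xi A_\xi)]$. The resulting bounds involve only $\|f\|_\infty$, so they extend to bounded Borel $f$.

Let $|f|\le1$ depend only on the points in $(0,L]$. Let $0\le\varphi\le1$ be a smooth cutoff equal to $1$ on $[0,e^4L]$. The flow of $x\varphi(x)$ shows that $F(u)=\mathbb Ef(e^ux)$ has first and second derivatives bounded by $C_L$ on $[-2,2]$. This proves the first assertion.

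Let $\zeta=\log(\psi'(0)/c)$ when this lies in $[-1,1]$, and $\zeta=0$ otherwise. The second case has probability $O(n^{-2})$. Put $\hat c=ce^{\mathbb E\zeta}$. In the first case,
$$4n^2t_i/\hat c=e^{\zeta-\mathbb E\zeta}\chi(x_i),\qquad\chi(x)=4n^2\psi(x/4n^2)/\psi'(0)\ge x.$$
Only points $x_i\le e^2L$ can be sent into $(0,L]$. The points of $t$ beyond the $n$th can matter only if $x_n\le e^2L$, which has probability $O(n^{-2})$ by (4.5).

By (4.2), $\|\varphi\cdot(\chi-\mathrm{id})\|_{C^2}\le C_Ln^{-2}$. Condition on $\psi$ and apply (4.13) to $\chi_u=\mathrm{id}+u\varphi\cdot(\chi-\mathrm{id})$, $0\le u\le1$. This gives
$$\mathbb Ef(4n^2t/\hat c)=\mathbb EF(\zeta-\mathbb E\zeta)+O(n^{-2}).$$
By Taylor's formula, the right side is $F(0)+O(n^{-2})$. ∎

### 4.6 Passage to the Bessel process

*Proof of Theorem 1.1.* Propositions 4.2 and 4.3 let us apply Lemma 4.4 with $c=N^2/\tau^2$. We get $\tilde\tau=\tau(1+O(1/N))$ with
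$$d_L(4\tilde\tau^2t,\mathcal J_n)\le C_LN^{-2},\qquad d_L(4\tau^2t,\mathcal J_n)\le C_LN^{-1}. \tag{4.14}$$

Take $\sigma=\frac R2\delta_R$ and let $R\to\infty$ with $N$ fixed. Then $P_{N,R,\sigma}$ tends to the Laguerre ensemble in total variation, and $\tau^2\to N$. Since (4.14) is uniform, it holds in this limit. Hence $\mathcal J_n\to\mathcal B$ in distribution.

To obtain a rate, let $y'$ be the Jacobi ensemble with $2n$ points, and let $\Delta'$ be its error term from Lemma 4.1. Given the other points, its first $N$ points have law $P_{N,R,\sigma}$ with
$$R=y'_{N+1},\qquad\sigma=\tfrac12\delta_1+\sum_{i>N}\delta_{y'_i}.$$
Let $\tau'$ be the corresponding random scale, and let $m=\sum_{i\le2n}\delta_{y_i'}$.

Apply Step 2 of Proposition 4.3 with $\psi=\mathrm{id}$, and with $\Delta'$ and $2n$ in place of $\mathcal E$ and $N$. It gives $|S_m(b)-2n|\le C[\Delta']$ for $1/8\le b<1$. Very likely $R>1/4$ and $[\Delta']\le n^\varepsilon$. Then (3.4) gives $\tau'\le T(R)\le2n+C(1+[\Delta'])$. By (3.1), $b_*\ge1/8$, and therefore $\tau'\ge S_m(b_*)\ge2n-C[\Delta']$.

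By Proposition 4.3, Lemma 4.4 now applies to $y'$ with $c=1/4$. Thus
$$d_L(c_n\mathcal J_{2n},\mathcal J_n)\le C_Ln^{-2},\qquad c_n=1+O(1/n).$$
Put $a_n=\prod_{k\ge0}c_{2^kn}=1+O(1/n)$. Summing along $n,2n,4n,\dots$ and using $\mathcal J_n\to\mathcal B$, we obtain
$$d_L(\mathcal J_n,a_n\mathcal B)\le C_Ln^{-2}. \tag{4.15}$$
With (4.14), this proves the second bound of the theorem for $\hat\tau^2=\tilde\tau^2/a_n$. The first assertion of Lemma 4.4 passes to the limit as
$$d_L(e^u\mathcal B,\mathcal B)\le C_L|u|, \tag{4.16}$$
and the first bound follows. ∎

## 5. Proofs of the corollaries

*Proof of Corollary 1.2.* Dilate so that $4\hat\tau^2=1$. Then $b_*\asymp N^2$ by (3.1). Put $\tilde K=(xy)^{-\nu/2}K_N$ and $\tilde J=(xy)^{-\nu/2}J_\nu$. The function $\tilde J$ is entire, and $\tilde J(0,0)>0$.

We first show that $\tilde K$ is bounded on each fixed complex bidisc, for large $N$. By (3.1), $|V'(z)|\le4N/b_*$ for $|z|\le b_*/2$. Hence $V=O(1/N)$ on bounded sets, and $e^{-V(t)}\ge(1-2t/b_*)^{2N}$ on $[0,b_*/2]$. Let $\deg P<N$ and $\int_0^R|P|^2t^\nu e^{-2V}dt=1$. Then $P(t)(1-2t/b_*)^{2N}$ has degree less than $3N$, and norm at most $1$ in $L^2([0,b_*/2],t^\nu dt)$. Thus
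$$|P(z)|^2\le|1-2z/b_*|^{-4N}(2/b_*)^{\nu+1}\sum_{k<3N}|\varphi_k(2z/b_*)|^2,$$
where the $\varphi_k$ are orthonormal for $t^\nu dt$ on $[0,1]$. Their hypergeometric series gives $|\varphi_k(z)|\le C(k+1)^{\nu+1/2}e^{Ck\sqrt{|z|}}$. So $P$ is uniformly bounded on bounded sets. The extremal property of the kernel and the Cauchy–Schwarz inequality give the same for $\tilde K$.

We also use the following interpolation fact. Let $D$ belong to a family of holomorphic functions that is eventually bounded on each bidisc, and let $\Sigma$ be a fixed real square. If $\|D\|_{L^1(\Sigma)}\le\gamma<1$, then $|D|\le C_{L,\delta}\gamma^{1-\delta}$ on the bidisc of radius $L$, for every $\delta>0$.

To see this, take $L$ so large that the bidisc contains $\Sigma$. On polynomials of degree at most $k$ in each variable, the supremum over the bidisc is at most $A^k$ times the $L^1(\Sigma)$ norm, where $A=A(L,\Sigma)>1$. Taylor approximation from radius $\rho$ therefore gives $\sup|D|\le A^k\gamma+C_\rho(2AL/\rho)^k$. Choose $A^k\asymp\gamma^{-\delta}$ and $\rho=2LA^{1+1/\delta}$.

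The number of points in $(0,L]$ has bounded moments, by Hadamard's inequality. So Theorem 1.1 and Hölder's inequality show that the correlation functions $\rho_1,\rho_2$ differ from those of $\mathcal B$ by $O(N^{-2+\delta})$ locally in $L^1$, for every $\delta>0$. Since $K_N(x,y)^2=\rho_1(x)\rho_1(y)-\rho_2(x,y)$, interpolation gives $\tilde K^2-\tilde J^2=O(N^{-2+\delta})$ on bounded sets.

On a small real square at the origin, $\tilde K$ therefore does not vanish, and it is positive on the diagonal. On that square, $|\tilde K-\tilde J|\le C|\tilde K^2-\tilde J^2|$. Interpolating again gives $\tilde K-\tilde J=O(N^{-2+\delta})$ on bounded sets. Replacing $\hat\tau$ by $\tau$ costs $O(1/N)$. ∎

*Proof of Corollary 1.3.* By Theorem 1.1 and (4.16),
$$d_L(P_{X,R},\mathcal B)\le C_L\big(N(R)^{-1}+|\tau_R-\tfrac12|\big). \tag{5.1}$$
So (1) implies (3), by Proposition 2.2. Clearly (3) implies (2).

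Assume (2), and let $\tau_R\to\tau_\infty\in[0,\infty]$ along a sequence. By Theorem 1.1, the limiting process is empty if $\tau_\infty=0$, and is $\mathcal B/(4\tau_\infty^2)$ if $0<\tau_\infty<\infty$. So a finite $\tau_\infty$ must equal $1/2$.

Suppose that $\tau_\infty=\infty$, and put $\eta=\tau_R^2/N^2$. Then $n\sqrt\eta\to\infty$, and $\eta\le4/b_*\to0$. Lemma 4.1 at the points $\eta w$ shows that $(n\sqrt\eta)^{-1}\sum_i\delta_{y_i/\eta}$ tends vaguely in probability to $dx/(\pi\sqrt x)$. So the number of $y_i$ in $[2\eta,3\eta]$ tends to infinity. By Proposition 4.3, $\eta\psi'(0)\to1$ in probability. By (4.3), these points are mapped into $[1,4]$ with probability tending to one, which contradicts (2).

Thus $\tau_R\to1/2$, and (1) follows from Proposition 2.2.

For $\beta=2$, statement (1) implies convergence of the kernels, by Proposition 2.2 and Corollary 1.2. Convergence of the kernels implies (2), by the Fredholm expansion of the Laplace functional. ∎

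*Proof of Corollary 2.1.* (a) By (4.5), $\|\sum_{x_i>M}1/x_i\|_{L^2}\le CM^{-1/2}$ for $\mathcal J_n$, and hence for $\mathcal B$.

For $4n^2>R$, the conditional law of $\mathcal J_n$ on $(0,R]$ given $\mathcal F_R$ is $P_{N(R),R,\sigma}$ with $\sigma=\frac12\delta_{4n^2}+\sum_{x_i>R}\delta_{x_i}$. Deleting the part of $\sigma$ beyond $M\ge2R$ changes this law by at most $CRN(R)\int_{p>M}d\sigma/p$ in total variation. The expectation of this error is $O_R(M^{-1/2}+n^{-2})$. The truncated law depends only on points in $(0,M]$, where $\mathcal J_n\to\mathcal B$ in total variation. Letting $n\to\infty$ and then $M\to\infty$ shows that $\mathcal B$ is Gibbs.

The same tail bound lets us pass to the limit in Lemma 4.1:
$$\Big\|\sum_{x\in\mathcal B}\frac1{z-x}+\frac1{2\sqrt{-z}}\Big\|_{L^q}\le\frac{C_q}{\operatorname{Im}z},\qquad z\in\mathbb H. \tag{5.2}$$
Let $\mathcal E_R(w)$ be $2R$ times the expression inside the norm, evaluated at $z=2Rw$. By (4.1), $[\mathcal E_R]$ has bounded moments. The contour argument for (4.10), with $\psi=\mathrm{id}$, gives
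$$|S_X(b)-\tfrac12|\le C[\mathcal E_R]R^{-1/2},\qquad R/4\le b\le R.$$

The event $[\mathcal E_R]\le R^{1/4}$ fails with probability $O(R^{-2})$. On this event, convergence of Stieltjes transforms gives $N(R)\sim\sqrt R/\pi$, uniformly. The Borel–Cantelli lemma along integers then yields (1.1). On the same event, (3.5) and (3.1) give $b_*\ge(4/\pi^2-o(1))R\ge R/4$. Hence $|\tau_R-\frac12|\le C[\mathcal E_R]R^{-1/2}$ by (3.5), and (5.1) completes the proof of (a).

(b) By (a), $\mathbb P(A\mid\mathcal F_R)\to\mathbb P(A)$ in $L^1$ for every event $A$ that depends on a bounded interval. So $\mathcal F_\infty$ is trivial.

By (5.2), the variables
$$Y_\lambda=\sum_{x\in\mathcal B}\frac{i\lambda}{i\lambda-x}+\frac{i\lambda}{2\sqrt{-i\lambda}}$$
are bounded in $L^2$. Let $Y$ be a weak limit along a sequence $\lambda\to\infty$. For each $R$ we have $Y_\lambda=N(R)+Y_\lambda^{\rm out}+o(1)$ in $L^2$, where $Y_\lambda^{\rm out}$ depends only on $X\cap(R,\infty)$. Thus $Y$ is $\mathcal F_R$-measurable for every $R$, and so it is constant. Then $N(R)$ is the weak limit of $Y-Y_\lambda^{\rm out}$, and is therefore a function of $X\cap(R,\infty)$.

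(c) The Gibbs property is preserved by dilations and mixtures, so $c\mathcal B$ is Gibbs.

Conversely, let $X$ be Gibbs and let $R\to\infty$ along the integers. By backward martingale convergence, the law of $t_1$ under $P_{X,R}$ converges almost surely to the conditional law of $p_1$ given $\mathcal F_\infty$. This is a probability measure on $(0,\infty)$. By Theorem 1.1, the law of $4\tau_R^2t_1$ also converges to such a measure. Hence $1/(4\tau_R^2)$ converges almost surely to some $c(X)\in(0,\infty)$.

It follows that $d_L(P_{X,R},c(X)\mathcal B)\to0$ for almost every $X$. For $R>L$, the average of $P_{X,R}$ over $X$ agrees on $(0,L]$ with the law of $X$. Letting $R\to\infty$ proves (c). ∎

## 6. The Loewner evolution

It remains to prove Proposition 4.2. We grow a random slit between the first $n$ particles and the frozen charges. Mapping out the slit sends the frozen charges far away and leaves a Jacobi ensemble.

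### 6.1 Separating the charges

Condition on $R$, $\sigma$ and $t_N$, and fix an integer $j\ge1$. Obtain a finitely supported measure $\sigma_j$ from $\sigma$ by discarding the mass beyond $jR$ and moving each remaining $p$ to $(R/j)(\lceil jp/R\rceil+2)$.

We use marked points $v_k$ with exponents $e_k$. The first three are
$$(v_0,e_0)=(0,\alpha-1),\qquad(v_1,e_1)=(t_N,\beta/2),\qquad(v_2,e_2)=(t_N+2R/j,\ \beta/2-1).$$
The others are the atoms of $\sigma_j$, with exponents equal to $\beta$ times their masses. Put $W_0=t_N+R/j$. Let $0<x_1<\dots<x_n<v_1$ have density proportional to $\Phi(x;W_0,v)$, where
$$\Phi(x;W,v)=\prod_{i<l}(x_l-x_i)^\beta\prod_i\Big((W-x_i)\prod_k|v_k-x_i|^{e_k}\Big).$$
Since $e_1+1+e_2=\beta$, dominated convergence shows that the law of $x$ tends, as $j\to\infty$, to the conditional law of $(t_1,\dots,t_n)$.

### 6.2 The evolution

Given $x$, let $g_0(z)=z$ and solve
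$$\partial_sg_s(z)=\frac1{g_s(z)-W_s},\qquad dW_s=\sqrt\beta\,dB_s+\Big(\sum_k\frac{e_k}{W_s-g_s(v_k)}+\sum_i\frac\beta{W_s-g_s(x_i)}\Big)ds, \tag{6.1}$$
where $B$ is a standard Brownian motion. Up to a linear time change, this is an $\mathrm{SLE}_{2\beta}(\rho)$ process. Write $\mathbb P_x$ for the law of $W$. Write $\mathbb Q$ for the law obtained by omitting the sum over $i$; it does not depend on $x$.

Let $D_-=W-g(v_1)$ and $D_+=g(v_2)-W$. Under either law,
$$\frac d{ds}(D_-+D_+)=\frac1{D_-}+\frac1{D_+}\ge\frac4{D_-+D_+}. \tag{6.2}$$
So the two gaps cannot be small at the same time. Since $e_0>-1$, the drift of $D_\pm$ is at least $\beta/(2D_\pm)-C'/D_\mp$, where $C'$ depends on $n$ and the exponents. While one gap is small, it therefore dominates a multiple of a two-dimensional Bessel process with an added bounded drift. Hence neither gap vanishes, and the solution exists for all time.

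Let $\varsigma$ be the first time at which $D_-$ reaches $\Lambda=10jR(1+\sum_k|e_k|)$. This time is almost surely finite. Otherwise (6.2) would give $D_+\to\infty$, so the drift of $D_-$ would eventually be bounded below. A large Brownian increment would then take $D_-$ beyond $\Lambda$.

Put $d=g_\varsigma(v_1)-g_\varsigma(0)$. Since $0<g_\varsigma'\le1$ on $[0,v_1]$, we have $d\le R$. Define
$$\psi(w)=g_\varsigma^{-1}\big(g_\varsigma(0)+d\cdot w\big),\qquad y_i=\psi^{-1}(x_i).$$
The half-line $(-\infty,v_1]$ has not been swallowed, so Schwarz reflection shows that $\psi\in\mathcal P$.

### 6.3 The law of the transformed particles

Put $Z_i=W-g(x_i)$. Under $\mathbb Q$, Itô's formula gives
$$d\log\big(Z_i\,g'(x_i)\big)=\frac{dW}{Z_i}-\frac{\beta\,ds}{2Z_i^2},\qquad d\log|g(x_i)-g(x_l)|=-\frac{ds}{Z_iZ_l},$$
$$d\log|g(x_i)-g(v_k)|=-\frac{ds}{Z_i(W-g(v_k))}.$$
Consider the Schramm–Wilson process
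$$\mathcal D_s=\frac{\Phi(g_s(x);W_s,g_s(v))}{\Phi(x;W_0,v)}\prod_ig_s'(x_i).$$
In $d\log\mathcal D$, the terms containing the $v_k$ cancel against the drift of $W$. What remains is
$$d\log\mathcal D=\vartheta\,dB-\tfrac12\vartheta^2ds,\qquad\vartheta=\sqrt\beta\sum_iZ_i^{-1}.$$
Neither evolution has a collision, and $\varsigma$ is finite under both. Girsanov's theorem, after localisation, therefore gives $d\mathbb P_x/d\mathbb Q=\mathcal D_\varsigma$ for the path stopped at $\varsigma$. So the joint law of $x$ and the stopped path is proportional to
$$\Phi\big(g_\varsigma(x);W_\varsigma,g_\varsigma(v)\big)\prod_ig_\varsigma'(x_i)\,dx\,d\mathbb Q.$$

The last product is the Jacobian of $x\mapsto g_\varsigma(x)$. Given the path, and hence given $\psi$, the density of $y$ is thus proportional to the Jacobi density multiplied by
$$\prod_i\Big((1-y_i/\tilde W)\prod_{k\ge2}(1-y_i/\tilde v_k)^{e_k}\Big)=e^{O(n/j)}. \tag{6.3}$$
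Here $\tilde W$ and $\tilde v_k$ are the images of $W_\varsigma$ and $g_\varsigma(v_k)$ under $z\mapsto(z-g_\varsigma(0))/d$. All of them are at least $\Lambda/R$.

### 6.4 The field estimate

For $z\in\mathbb H$, up to its swallowing time, put
$$\mathfrak h_s(z)=\log(g_s(z)-W_s)+\sum_ke_k\log(g_s(z)-g_s(v_k))+\beta\sum_i\log(g_s(z)-g_s(x_i))+(1-\tfrac\beta2)\log g_s'(z).$$
The same Itô identities, now under $\mathbb P_x$, give $d\mathfrak h_s(z)=-\sqrt\beta\,dB_s/(g_s(z)-W_s)$. Differentiating in $z$,
$$M_s(z):=\mathfrak h_s'(z)-\mathfrak h_0'(z)=\sqrt\beta\int_0^s\frac{g_u'(z)}{(g_u(z)-W_u)^2}\,dB_u.$$

Let $\Upsilon_s(z)=\operatorname{Im}g_s(z)/|g_s'(z)|$. By (6.1),
$$\partial_s\Upsilon_s^{-2}=\frac{4|g_s'|^2}{|g_s-W_s|^4}.$$
So the quadratic variation of $M(z)$ up to time $s$ is at most $\beta/(4\Upsilon_s^2)$. This bound does not involve the charges, which is why all our estimates are uniform.

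Stop when $\Upsilon_s=2^{-k}\operatorname{Im}z$, apply the Burkholder–Davis–Gundy inequality, and sum over $k\ge1$. This gives
$$\mathbb E_x\Big[\mathbf 1_{z\in\psi(\mathbb H)}\,(\Upsilon_\varsigma|M_\varsigma|)^q\,\frac{\Upsilon_\varsigma}{\operatorname{Im}z}\Big]\le C_q\sum_k2^{-k}\le C_q. \tag{6.4}$$
Put $\ell=x_{\lceil n/2\rceil}$. Integrate (6.4) against $\ell(\ell+|z|)^{-3}dA(z)$, whose total mass is an absolute constant. Then substitute $z=\psi(w)$, for which $\Upsilon_\varsigma=\eta|\psi'(w)|$.

On the event $E$ we have $\psi'(0)/4\le\ell\le3\psi'(0)$, by (4.3). For $w\in\mathbb H$ with $|w|<5$, formula (4.2) gives $|\psi(w)|\le25\psi'(0)/\eta$. Koebe's distortion theorem gives $|\psi'(w)|\ge c\eta^C\psi'(0)$, with absolute constants. Hence, for an absolute constant $c_0$,
$$\mathbb E\Big[\mathbf 1_E\int_{w\in\mathbb H,\ |w|<5}\eta^{q+c_0}\,|\psi'(w)M_\varsigma(\psi(w))|^q\,dA\Big]\le C_q. \tag{6.5}$$

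Let $\mathcal G_j$ be defined like $\mathcal G$, with $x$ and $\sigma_j$ in place of $t$ and $\sigma$. The Schwarz–Pick lemma gives $|\psi'/(\psi-v)|\le1/\eta$ for every real $v$. Therefore
$$\psi'\cdot(\mathfrak h_0'\circ\psi)=\beta\,\psi'\cdot(\mathcal G_j\circ\psi)+O(1/\eta).$$
For $|w|<5$, the choice of $\Lambda$ and Bieberbach's inequality $|\psi''/\psi'|\le4/\eta$ give
$$\psi'\cdot(\mathfrak h_\varsigma'\circ\psi)=\beta G+\frac{\alpha-1}w+\frac{\beta/2}{w-1}-\big(1-\tfrac\beta2\big)\frac{\psi''}{\psi'}+O(1)=\beta G+O(1/\eta).$$
Subtracting, and using (6.5) and (4.1), we obtain (4.6) with $\mathcal G_j$ in place of $\mathcal G$, uniformly in $j$.

### 6.5 Removing the separation

*Proof of Proposition 4.2.* Let $j\to\infty$ with $N$ fixed. By Section 6.1, $(R,\sigma,t_N,x)$ converges in law to $(R,\sigma,t_N,(t_1,\dots,t_n))$. By (6.3), the conditional law of $y$ given $\psi$ converges uniformly in total variation to the Jacobi law.

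Since $x_1=\psi(y_1)$, the bounds (4.3) show that $\log\psi'(0)$ is tight. Hence $\psi$ is tight in $\mathcal P$. Take a subsequential limit in law of $(R,\sigma,t_N,x,y,\psi)$. In the limit, $y$ is a Jacobi ensemble independent of $\psi$, and $t_i=\psi(y_i)$ for $i\le n$.

Along this subsequence, $\mathcal G_j$ converges jointly to $\mathcal G$, locally uniformly in $\mathbb H$. The event $E$ is open and $[\,\cdot\,]$ is lower semicontinuous, so (4.6) passes to the limit. ∎
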